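\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{conj}{Twist Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@{\medskipamount}{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother

\begin{document}

\title[Isomorphisms of two-dimensional Artin groups]{The isomorphism problem for two-dimensional Artin groups}
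\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Artin group is isomorphic to a given two-dimensional Artin group if and only if their presentation graphs are twist-equivalent. This extends the solution of the large-type case by Vaskou and Martin--Vaskou. We show that a two-dimensional Artin group determines its Coxeter group up to angle-compatible isomorphism, and then apply Fioravanti's twist theorem for Coxeter groups.

As a corollary, we determine which classes of two-dimensional Artin groups are invariant under isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

A finite simplicial graph $\Gamma$ whose edges carry integer labels $m\geq 2$ is called a presentation graph. It defines an Artin group $A_\Gamma$ and a Coxeter group $W_\Gamma$. Different graphs may define isomorphic groups, and the Isomorphism Problem asks exactly when this happens. For Coxeter groups, its solution was recently completed by Fioravanti \cite{Fio}. For Artin groups, the expected answer is that the twists of Brady--McCammond--M\"uhlherr--Neumann \cite{BMMN} are the only source of ambiguity:

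\begin{conj}
Two Artin groups are isomorphic if and only if their presentation graphs are twist-equivalent.
\end{conj}

We study this conjecture for \textbf{two-dimensional} graphs, those in which the labels $p,q,r$ of each triangle satisfy $1/p+1/q+1/r\leq 1$. They include all triangle-free graphs and all graphs of large type (where every label is at least $3$). For such a graph, a \textbf{twist} is the following operation: write $\Gamma$ as a union of two subgraphs whose intersection is a single edge with odd label, and glue them back with the two ends of that edge exchanged. Graphs are \textbf{twist-equivalent} if they become isomorphic after finitely many twists. Our main result is:

\begin{thmA}
Let $\Gamma$ be a two-dimensional presentation graph, and let $\Lambda$ be any presentation graph. Then $A_\Gamma\cong A_\Lambda$ if and only if $\Gamma$ and $\Lambda$ are twist-equivalent.
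\end{thmA}

The closest earlier result is the case where $\Gamma$ is of large type. Vaskou \cite{Vas} solved the Isomorphism Problem within that class, and Martin--Vaskou \cite{MV} showed that the class is invariant under isomorphism, leaving the two-dimensional problem open. Several invariants of two-dimensional graphs were known, involving their labels and Euclidean triangles \cite{Vas,MV}, their girth and, in hyperbolic type, their weighted girth \cite{Sar}. Jones--Mangioni--Sartori showed for all Artin groups that the subgroups carried by maximal $2$-connected subgraphs are preserved by isomorphisms \cite{JMS1}, and proved a combination theorem for the Twist Conjecture \cite{JMS2}. In other directions, the problem has been solved within the classes of right-angled \cite{Dro}, spherical \cite{Par}, and spherical or affine \cite{HNRSV} Artin groups, and for some families of even Artin groups \cite{BP}.

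An Artin group is \textbf{rigid} if it has only one presentation graph up to isomorphism. Since a twist-equivalence class is finite and can be listed, we get:

\begin{corB}
There is an algorithm which, given a two-dimensional graph $\Gamma$, lists all presentation graphs $\Lambda$ with $A_\Lambda\cong A_\Gamma$. The group $A_\Gamma$ is rigid if and only if every twist of $\Gamma$ is isomorphic to $\Gamma$. In particular, all even two-dimensional Artin groups are rigid.
\end{corB}

Martin--Vaskou ask which classes of Artin groups are invariant under isomorphism, and Sartori \cite{Sar} asks whether the numbers of vertices and edges are invariants. Theorem~A answers both questions in dimension two:

\begin{corC}
A class of two-dimensional Artin groups, defined by a condition on presentation graphs, is invariant under isomorphism among all Artin groups if and only if the condition is preserved by twists. Moreover, a two-dimensional Artin group determines the number of vertices and the multiset of labels of its graph.
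\end{corC}

Large type is such a condition, so this contains the main theorem of \cite{MV}. Being $(2,2)$-free, that is, having no two adjacent edges labelled $2$, is not: a path labelled $2,3,2$ twists to a tripod.

To prove Theorem~A, we pass to Coxeter groups. An isomorphism $W_\Lambda\to W_\Gamma$ is \textbf{angle-compatible} if it sends each vertex and each edge of $\Lambda$, seen as a set of generators, to a conjugate of a vertex or edge of $\Gamma$. The bulk of this article is the proof of the following statement.

\begin{thmD}
If $\Gamma$ is two-dimensional and $A_\Lambda\cong A_\Gamma$, then $\Lambda$ is two-dimensional and there is an angle-compatible isomorphism $W_\Lambda\to W_\Gamma$.
\end{thmD}

Theorem~A then follows from the main theorem of the preprint \cite{Fio}. Theorem~D does not depend on that preprint, and it already implies the invariance of large type. We do not prove the Twist Conjecture for graphs containing a spherical triangle: our control of centralisers relies on the Deligne complex having dimension two.

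The difficulty created by the label $2$ is that isomorphisms need not descend to the Coxeter groups. If every edge at a generator $s$ is labelled $2$, then $s$ can be replaced by $sw$ for any word $w$ in the other generators that commute with all neighbours of $s$. A less obvious example occurs in the triangle group with $m_{ab}=2$ and $m_{ac}=m_{bc}=4$, which has an automorphism fixing $a$ and $c$ and sending $b$ to $(bcac)^{-1}$ (compare \cite{CC}). We show that, for $2$-connected graphs, a generator can only escape the conjugacy classes of the standard generators and their inverses if all its edges are labelled $2$, or if it has valence two and lies in a Euclidean triangle. We then correct the isomorphism in each of these situations.

The article is organised as follows. Section~\ref{sec:background} collects background material. In Section~\ref{sec:large} we describe the elements whose centraliser contains a non-abelian free group. The use of centralisers and minsets follows \cite{Cri,Vas,MV}, and the tiling of flats follows Martin--Przytycki \cite{MP2}. In Section~\ref{sec:compare} we use this description to compare two standard generating sets of one group. Theorems~A and~D are proved in Section~\ref{sec:proof}, by comparing splittings in the manner of JSJ theory \cite{GL,MT,JMS1}.

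\section{Background on Artin groups and Deligne complexes}\label{sec:background}

This section fixes notation and states the results that we take from the literature.

\paragraph{Artin bases and parabolic subgroups.}
An \textbf{Artin basis} of a group $G$ is a finite subset $S$, together with a presentation graph $\Gamma_S$ on the vertex set $S$, such that
$$G=\big\langle\, S \ \big|\ \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}} \ \text{ for each edge } \{s,t\} \text{ of } \Gamma_S\,\big\rangle .$$
The Coxeter group $W_S$ is the quotient of $G$ by the relations $s^2=1$, $s\in S$. We identify induced subgraphs with their vertex sets, and write $A_X\leq G$ and $W_X\leq W_S$ for the subgroups generated by $X\subseteq S$. By \cite{vdL}, $X$ is an Artin basis of $A_X$, and $A_X\cap A_Y=A_{X\cap Y}$. Conjugates of the $A_X$ are \textbf{parabolic}.

The \textbf{odd components} of $\Gamma_S$ are the components left after deleting the edges with even label. Generators in the same odd component are conjugate, and the abelianisation of $G$ is free abelian on the set of odd components. In particular, no generator is a proper power.

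From now on, all graphs are two-dimensional. A set $X\subseteq S$ is \textbf{independent} if it contains no edge; then $A_X$ is free. We denote by $X^\perp$ the set of vertices joined to every vertex of $X$ by an edge labelled $2$. No triangle has two labels $2$. Hence $X^\perp$ is independent if $X\neq\varnothing$, and is empty if $X$ contains an edge. The next lemma is a special case of Godelle's ribbon theorem.

\begin{lem}[{\cite[Definition 4.1, Corollary 4.12]{God}}]\label{lem:ribbon}
Let $X,Y\subseteq S$, with $X$ independent and $|X|\geq 2$. If $gA_Xg^{-1}\subseteq A_Y$, then $X\subseteq Y$ and $g\in A_Y\cdot A_{X^\perp}$.
\end{lem}

A generator $s$ is \textbf{right-angled} if all its edges are labelled $2$. Its centraliser is then
\begin{equation}\label{eq:RA}
C(s)=\langle s\rangle\times A_{s^\perp}.
\end{equation}
Indeed, $G$ is the amalgam of $\langle s\rangle\times A_{s^\perp}$ and $A_{S\setminus\{s\}}$ over $A_{s^\perp}$, and $s$ is not conjugate into the edge group, so it fixes only one vertex of the Bass--Serre tree.

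A triangle $\Delta$ of $\Gamma_S$ is \textbf{Euclidean} if its labels are $(3,3,3)$, $(2,3,6)$ or $(2,4,4)$. The conjugates of $A_\Delta$ are then called \textbf{Euclidean parabolics}. The three possible groups have abelianisations of rank $1$, $2$ and $3$ respectively. No vertex of a Euclidean triangle is right-angled.

\paragraph{Twists.}
Consider a partition $S=X\sqcup K\sqcup K^\perp\sqcup Y$, where $K$ is irreducible, $W_K$ is finite, and no edge joins $X$ to $Y$. The associated \textbf{elementary twist} of the Coxeter generating set $S$ conjugates $Y$ by the longest element of $W_K$.

\begin{thm}[{\cite[Theorem A]{Fio}}]\label{thm:Fio}
Let $S$ and $R$ be Coxeter generating sets of a group. Suppose that every subset of $R$ with at most two elements that generates a finite subgroup has a conjugate contained in $S$. Then $S$ and $R$ differ by finitely many elementary twists and a conjugation.
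\end{thm}

For a two-dimensional graph, $K$ is a vertex or an edge with label at least $3$. If $K$ is a vertex or has even label, the longest element is central in $W_K$ and the graph does not change. If $K$ has odd label, then $K^\perp=\varnothing$ and we recover the twists of the introduction. These preserve two-dimensionality, as each triangle lies on one side of $K$. They also preserve the Artin group, as one sees by conjugating $Y$ by the Garside element of $A_K$ \cite{BMMN}.

\paragraph{Dihedral Artin groups.}
Let $e=\{a,b\}$ be an edge with label $m\geq 3$. The centre of $A_e$ is infinite cyclic, generated by a power $z_e$ of $ab$. The quotient $A_e/\langle z_e\rangle$ is $\Z/2*\Z/m$ for $m$ odd and $\Z*\Z/(m/2)$ for $m$ even, and $C_{A_e}(a)=\langle a,z_e\rangle$; see \cite{Cri}. It follows that $A_e$ determines $m$, that $A_e$ is not the product of $\Z$ with a free group, and that non-central elements of $A_e$ have solvable centralisers in $A_e$.

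\begin{lem}\label{lem:dihedral}
Let $t,t'\in A_e$ each be conjugate in $A_e$ to one of $a^{\pm1},b^{\pm1}$.
\begin{enumerate}[(i)]
\item If $t$ and $t'$ commute, then $t'=t^{\pm1}$.
\item If $\{t,t'\}$ is an Artin basis of $A_e$, it is conjugate to $\{a,b\}$ or $\{a^{-1},b^{-1}\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $t'=t^iz_e^j$. The group $A_e/\langle z_e\rangle$ acts on a tree with finite stabilisers, with $a$ and $b$ having the same positive translation length. Hence $i=\pm1$. The exponent sum of $z_e$ is at least $4$, so $j=0$.

(ii) The pair is the image of $\{a,b\}$ under an automorphism. By \cite{GHMR}, $\mathrm{Out}(A_e)$ is generated by the inversion of both generators if $m$ is odd, and is a copy of $D_\infty\times\Z/2$ acting faithfully on the abelianisation if $m$ is even. In the even case, our automorphism acts on the abelianisation as a signed permutation preserving $\pm(a+b)$. Such a map is induced by exchanging the generators, inverting both, doing both, or doing neither.
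\end{proof}

\paragraph{The Deligne complex.}
Assume that $\Gamma_S$ is connected and has an edge. The \textbf{Deligne complex} $D=D_S$ is the geometric realisation of the poset of cosets $g\{1\}$, $g\langle s\rangle$ and $gA_e$, where $s$ is a vertex and $e$ an edge of $\Gamma_S$. These cosets are the vertices of \textbf{type} $0$, $1$ and $2$. We write $v_e$ for the vertex $A_e$. An edge of $D$ joining $g\langle s\rangle$ to a vertex of type $2$ is \textbf{coloured}, with colour $s$, and its stabiliser is $g\langle s\rangle g^{-1}$. The other edges and all $2$-simplices have trivial stabilisers.

Each $2$-simplex is a Euclidean triangle with angle $\pi/2$ at its vertex of type $1$ and $\pi/2m_e$ at its vertex $gA_e$, the edges between types $0$ and $1$ having length $1$. With this metric, $D$ is CAT(0), and $G$ has cohomological dimension at most $2$ \cite{CD}. The links are as follows:
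\begin{itemize}
\item at type $0$, the graph $\Gamma_S$, an edge labelled $m$ having length $\pi-\pi/m$;
\item at type $1$, a complete bipartite graph with edges of length $\pi/2$;
\item at $gA_e$, a bipartite graph with edges of length $\pi/2m_e$, in which the directions of distinct coloured edges are at distance at least $\pi/m_e$.
\end{itemize}
Every element of $G$ is elliptic or hyperbolic \cite{Bri}. Elliptic elements have finite order in $W_S$, and are described by the following standard lemma.

\begin{lem}[{\cite[Section 4]{MP1}, see also \cite[Section 2]{MV}}]\label{lem:elliptic}
For $s\in S$ and $k\neq0$, the set $\Fix(s^k)=\Fix(s)$ is a convex tree made of coloured edges, and $C(s^k)=C(s)\cong\Z\times F$ with $F$ free. If $s$ has valence at least $2$, then $F$ is non-abelian. An elliptic element that is not conjugate to a power of a generator fixes exactly one point, which is a vertex of type $2$.
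\end{lem}

In particular, $v_e$ is the only point fixed by $A_e$, and $C(z_e^k)=A_e$ for $m_e\geq3$ and $k\neq0$.

If $x$ is hyperbolic, the union of its axes splits as $\Min(x)=\cY\times\R$. The group $C(x)$ preserves this splitting and acts on $\R$ by translations \cite[II.6.8]{BH}. As $D$ has dimension two, $\cY$ is a real tree (see \cite[Lemma 3.4]{Vas}). The stabiliser of a geodesic line of $D$ is solvable, because the pointwise stabiliser is cyclic.

\section{Elements with large centralisers}\label{sec:large}

We call an element $x\neq 1$ \textbf{large} if $C(x)$ contains a non-abelian free group. This notion does not refer to a basis. In this section $\Gamma_S$ is connected with at least one edge, and we prove:

\begin{prop}\label{prop:large}
Let $x\in G$ be large. Up to conjugation, one of the following holds:
\begin{enumerate}[(a)]
\item $x$ is a power of a generator;
\item $x$ is a power of some $z_e$, and $C(x)=A_e$;
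\item $x$ is hyperbolic and lies in a Euclidean parabolic;
\item $x$ is hyperbolic, and there are independent sets $X,Y\subseteq S$, each with at least two elements, such that $Y\subseteq X^\perp$, $x\in A_X$ and $C(x)=C_{A_X}(x)\times A_Y$.
\end{enumerate}
\end{prop}

We begin with case (c). For $X\subseteq S$, let $D_X\subseteq D$ be the subcomplex spanned by the vertices $hA_U$ with $h\in A_X$ and $U\subseteq X$. Two translates $gD_X$ and $g'D_X$ are disjoint unless $gA_X=g'A_X$.

\begin{lem}\label{lem:euclid}
Let $\Delta$ be a Euclidean triangle.
\begin{enumerate}[(i)]
\item If $e$ is an edge and $A_e\subseteq gA_\Delta g^{-1}$, then $e\subseteq\Delta$ and $g\in A_\Delta$.
\item If $x\in A_\Delta$ is hyperbolic, then $C(x)\subseteq A_\Delta$, and $x$ lies in no other Euclidean parabolic.
\end{enumerate}
\end{lem}

\begin{proof}
In the link of a vertex of $D_\Delta$, an embedded path that leaves the link in $D_\Delta$ and returns to it has length at least $\pi$. So the connected subcomplex $D_\Delta$ is locally convex, and therefore convex.

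(i) The group $A_e$ preserves $gD_\Delta$, so it fixes the projection of $v_e$ to $gD_\Delta$. Hence $v_e\in gD_\Delta$, which is the desired conclusion.

(ii) We first show that $\Min(x)\subseteq D_\Delta$. By convexity, $x$ has an axis in $D_\Delta$. The distance to $D_\Delta$ is convex and periodic along any axis, so each axis is contained in $D_\Delta$ or disjoint from it. If some axis were disjoint, the flat strip between the two axes would contain an axis $\ell$ lying in the frontier of $D_\Delta$. Every simplex containing a type $2$ vertex of $D_\Delta$ belongs to $D_\Delta$, so $\ell$ would consist of edges of $D_\Delta$ between types $0$ and $1$. But $\Delta$ is complete, so two such edges meet at a type $0$ vertex with angle less than $\pi$. This is a contradiction.

As $C(x)$ preserves $\Min(x)$, we get $C(x)\subseteq A_\Delta$. If $x$ also lies in a Euclidean parabolic $gA_{\Delta'}g^{-1}$, then $D_\Delta\cap gD_{\Delta'}$ contains a line. This line lies in a translate of $D_{\Delta\cap\Delta'}$, which is bounded unless $\Delta=\Delta'$. So $\Delta=\Delta'$ and $g\in A_\Delta$.
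\end{proof}

The next lemma is in the spirit of the analysis of flats in \cite{MP2}.

\begin{lem}\label{lem:tiling}
Let $R\subseteq D$ be a convex subset isometric either to the Euclidean plane, or to a Euclidean triangle whose sides consist of coloured edges. Then $R$ is a subcomplex, and one of the following holds:
\begin{enumerate}[(i)]
\item $R$ lies in a translate of $D_\Delta$, for some Euclidean triangle $\Delta$;
\item $R$ is a plane, and its coloured edges form a square grid. Each line of the grid has a single colour, and the sets $X$ and $Y$ of colours of horizontal and vertical lines satisfy $Y\subseteq X^\perp$. Moreover, $R$ lies in a translate of $D_{X\cup Y}$.
\end{enumerate}
\end{lem}

\begin{proof}
By invariance of domain, $R$ meets each open $2$-simplex in an open and closed subset. So $R$ is a union of closed $2$-simplices. A type $0$ vertex $g$ of $R$ is an interior point, so its link in $R$ is a cycle of $\Gamma_S$ of length $2\pi$. The labels of this cycle satisfy $\sum(1-1/m_i)=2$. Thus the cycle is a Euclidean triangle, or a $4$-cycle with all labels $2$. The star of $g$ in $R$ is accordingly a triangle or a square, which we call the \emph{tile} with centre $g$. It has a side of colour $s$, with midpoint $g\langle s\rangle$, for each vertex $s$ of the cycle, and a corner $gA_e$ of angle $\pi/m_e$ for each edge $e$ of the cycle.

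Suppose that two tiles share a coloured edge, of colour $s$. Each has angle $\pi$ at the type $1$ end of that edge, so they share a whole side and its two corners. Their cycles therefore have a path $t,s,u$ in common, and their centres lie in one coset of $\langle s\rangle$. If $m_{st}=m_{su}=2$, both tiles are squares. Otherwise, both are triangles with cycle $\{s,t,u\}$. Any two tiles are joined by a chain of adjacent tiles. So either all tiles have the same triangular cycle, and (i) holds, or all tiles are squares.

In the latter case $R$ has no acute corner, so it is a plane tiled edge-to-edge by congruent squares. The four coloured edges at a corner $gA_{\{s,t\}}$ have colours $s,t,s,t$ in cyclic order, with $m_{st}=2$. As every horizontal line meets every vertical line, (ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Suppose that $x$ is elliptic and not as in (a). By Lemma~\ref{lem:elliptic}, we may assume that $\Fix(x)=\{v_e\}$, so that $C(x)\subseteq A_e$. Since $x$ is large, $m_e\geq3$ and $x$ is central in $A_e$. This is (b).

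Suppose now that $x$ is hyperbolic and lies in no Euclidean parabolic. Write $\Min(x)=\cY\times\R$. A free subgroup of rank two in $C(x)$ stabilises no axis of $x$, so it fixes no point of $\cY$. Hence one of its elements acts hyperbolically on $\cY$, and $\cY$ contains a line. By a \emph{plane} we mean a set $\lambda\times\R$, with $\lambda$ a line of $\cY$. Planes are $x$-invariant, so by our assumption on $x$ they all satisfy Lemma~\ref{lem:tiling}(ii). Since $\cY$ is a tree, any two axes that each lie in a plane lie in a common plane.

Choose an axis $\ell$ that lies in a plane and avoids the countably many vertices of that plane. Choose a $2$-simplex $\sigma$ whose interior meets $\ell$. After conjugating $x$, we may assume that the type $0$ vertex of $\sigma$ is $1$. Let $U$ be the set of colours of the edges crossed by $\ell$. In a plane containing $\ell$, with sets of colours $X$ and $Y$, the line $\ell$ crosses every line of the grid to which it is not parallel. So $U$ is $X$, $Y$ or $X\cup Y$, and in all cases $X\cup Y\subseteq U\cup U^\perp$. Thus every plane containing $\ell$ lies in $D_{U\cup U^\perp}$.

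For $h\in C(x)$, some plane contains $\ell$ and $h\ell$, and therefore contains $h\sigma$. Hence $C(x)\subseteq A_{U\cup U^\perp}$. Either $U$ is independent, or $U=X\cup Y$ as above and $U^\perp=\varnothing$. In both cases we can write $A_{U\cup U^\perp}=A_X\times A_Y$, for some independent sets $X$ and $Y\subseteq X^\perp$. Being large, $x$ lies in one of the two free factors, say $A_X$, and $C(x)=C_{A_X}(x)\times A_Y$. Finally, $|Y|\geq2$ because $x$ is large, and $|X|\geq2$ because $x$ is hyperbolic.
\end{proof}

\section{Comparing two Artin bases}\label{sec:compare}

In this section, $S$ and $T$ are Artin bases of the same group $G$, and their graphs are two-dimensional, connected, and have at least one edge. We use the prefixes $S$- and $T$- to indicate the basis to which a notion refers. All statements remain true with $S$ and $T$ exchanged.

\begin{defin}
A generator $t\in T$ is \textbf{matched} if it is conjugate to $s^{\pm1}$ for some $s\in S$. Matched elements of $S$ are defined symmetrically.
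\end{defin}

\begin{lem}\label{lem:edges}
Let $f=\{t,t'\}$ be an edge of $\Gamma_T$.
\begin{enumerate}[(i)]
\item If $m_f\geq3$, then either $A_f$ is conjugate to $A_e$ for an edge $e$ of $\Gamma_S$, or $z_f$ is $S$-hyperbolic and $A_f$ lies in a Euclidean $S$-parabolic.
\item If $t$ and $t'$ are matched, then $f$ is conjugate to $\{a^{\pm1},b^{\pm1}\}$ for some edge $\{a,b\}$ of $\Gamma_S$ with label $m_f$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The element $z_f$ is large, and $C(z_f)=A_f$ is not the product of $\Z$ with a free group. So $z_f$ falls under case (b) or (c) of Proposition~\ref{prop:large}. In case (c), apply Lemma~\ref{lem:euclid}(ii).

(ii) We claim that $A_f$ fixes a point of $D_S$. If $m_f=2$, this holds because $t$ and $t'$ are commuting elliptic elements. Let $m_f\geq3$. If $z_f$ were hyperbolic, the action of $A_f=C(z_f)$ on the factor $\R$ of $\Min(z_f)$ would be a non-zero homomorphism $A_f\to\R$. This homomorphism would vanish on the elliptic elements $t$ and $t'$, which is absurd. So the claim follows from (i).

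As $A_f$ is not cyclic, we may assume that it fixes a vertex $v_e$, with $e=\{a,b\}$. The tree $\Fix(t)$ contains a coloured edge at $v_e$, and $t$ is not a proper power. Hence $t$ is conjugate in $A_e$ to one of $a^{\pm1},b^{\pm1}$, and so is $t'$. If $m_f=2$, then Lemma~\ref{lem:dihedral}(i) forces $m_e=2$, and we are done. If $m_f\geq3$, then $A_f=A_e$ by (i), and Lemma~\ref{lem:dihedral}(ii) applies.
\end{proof}

\begin{lem}\label{lem:unmatched}
Let $t\in T$ be unmatched, of valence at least $2$. Then $t$ is $S$-hyperbolic. If $t$ lies in a Euclidean $S$-parabolic $P$, then so do all its neighbours. If it lies in none, then $t$ is right-angled and falls under case (d) of Proposition~\ref{prop:large} for $S$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:elliptic}, $t$ is large and $C(t)\cong\Z\times F$, which excludes case (b) of Proposition~\ref{prop:large}. Case (a) is excluded because $t$ is unmatched and is not a proper power. So $t$ is hyperbolic.

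If $f$ is an edge at $t$ with $m_f\geq3$, then $A_f$ lies in a Euclidean $S$-parabolic, by Lemma~\ref{lem:edges}(i). This proves the last assertion. If $t\in P$, then that parabolic is $P$ by Lemma~\ref{lem:euclid}(ii). By the same lemma, the neighbours of $t$ along edges labelled $2$ lie in $C(t)\subseteq P$.
\end{proof}

The following lemma should be compared with \cite[Theorem E]{Vas}.

\begin{lem}\label{lem:same-euclid}
The Euclidean $S$-parabolics are exactly the Euclidean $T$-parabolics.
\end{lem}

\begin{proof}
Let $\Delta$ be a Euclidean triangle of $\Gamma_T$. We first show that $A_\Delta$ lies in a Euclidean $S$-parabolic. If a vertex of $\Delta$ is unmatched, this follows from Lemma~\ref{lem:unmatched}.

Otherwise, by Lemma~\ref{lem:edges}(ii), each of the three edge groups $A_f$ of $\Delta$ is the stabiliser of a type $2$ vertex of $D_S$ with label $m_f$. These three vertices are distinct, and they span a geodesic triangle whose sides lie in the trees $\Fix(t)$, $t\in\Delta$. At the vertex fixed by $A_f$, the two sides begin with coloured edges having different stabilisers. So the angle there is at least $\pi/m_f$, and the angle sum is at least $\pi$. By the Flat Triangle Lemma \cite[II.2.9]{BH}, the convex hull is a Euclidean triangle. By Lemma~\ref{lem:tiling}, it lies in $gD_{\Delta'}$ for some Euclidean triangle $\Delta'$ of $\Gamma_S$. The stabilisers of its corners generate $A_\Delta$, so $A_\Delta\subseteq gA_{\Delta'}g^{-1}$.

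By symmetry, $gA_{\Delta'}g^{-1}$ lies in a Euclidean $T$-parabolic $P$. As $W_\Delta$ has elements of infinite order, $A_\Delta$ contains a $T$-hyperbolic element. Lemma~\ref{lem:euclid}(ii) gives $P=A_\Delta$, and so $A_\Delta=gA_{\Delta'}g^{-1}$. The converse is symmetric.
\end{proof}

We can now describe the unmatched generators.

\begin{prop}\label{prop:unmatched}
Let $t\in T$ be unmatched, of valence at least $2$.
\begin{enumerate}[(i)]
\item If $t$ is not right-angled, then it has valence $2$ and belongs to a Euclidean triangle of $\Gamma_T$.
\item If $t$ is right-angled, there are $g\in G$ and independent sets $X,Y\subseteq S$ such that $Y\subseteq X^\perp$, $t\in gA_Xg^{-1}$ and $A_{t^\perp}=gA_Yg^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $t$ lies in a Euclidean $S$-parabolic $P$. By Lemma~\ref{lem:same-euclid}, $P$ is conjugate to $A_\Delta$ for a Euclidean triangle $\Delta$ of $\Gamma_T$. By Lemma~\ref{lem:unmatched}, $P$ contains $A_f$ for every edge $f$ at $t$. By Lemma~\ref{lem:euclid}(i), all these edges lie in $\Delta$. Thus $t$ is not right-angled, and the conclusion of (i) holds.

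Otherwise, $t$ is right-angled by Lemma~\ref{lem:unmatched}. After conjugating $S$, we have $t\in A_X$ and $C(t)=\langle t\rangle\times A_Y$, with $X,Y$ as in Proposition~\ref{prop:large}(d); here we use that $t$ is not a proper power. Let $u\in t^\perp$, and write $u=t^kw$ with $w\in A_Y$. Suppose that $k\neq0$. The generators $t$ and $u$ lie in different odd components, so the abelianisation shows that $w=t^{-k}u$ is not conjugate to a power of an element of $T$. Applying Lemma~\ref{lem:elliptic} to $T$, we get $C(w)=A_{\{t,u\}}\cong\Z^2$. But $w$ commutes with the non-abelian group $A_X$. Hence $k=0$, and $A_{t^\perp}\subseteq A_Y$. By \eqref{eq:RA}, both groups are complements of $\langle t\rangle$ in $C(t)$, so they are equal.
\end{proof}

\section{From Artin groups to Coxeter groups}\label{sec:proof}

We keep the assumptions of Section~\ref{sec:compare}. We treat $2$-connected graphs first, and then assemble them along cut vertices. Here a \textbf{$2$-connected} graph is a connected graph with at least three vertices and no cut vertex. The assembly requires a little more than angle-compatibility:

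\begin{defin}
An angle-compatible isomorphism $\theta\colon W_T\to W_S$ is \textbf{admissible} if $\theta(t)$ is conjugate to $s$ whenever $t\in T$ is conjugate in $G$ to $s^{\pm1}$, with $s\in S$.
\end{defin}

\paragraph{The case of $2$-connected graphs.}
Unmatched right-angled generators can be removed by an automorphism.

\begin{lem}\label{lem:exchange}
Suppose that $\Gamma_S$ and $\Gamma_T$ are $2$-connected, and that $S$ or $T$ contains an unmatched right-angled generator. Then there is an automorphism $\alpha$ of $G$ such that $\alpha(t)$ is conjugate to $t$ for every matched $t\in T$, and $\alpha(T)$ has more matched elements than $T$.
\end{lem}

\begin{proof}
Among the unmatched right-angled generators of both bases, choose one of least valence, and let $L$ be the subgroup generated by its neighbours. By Proposition~\ref{prop:unmatched}(ii), after replacing $S$ by a conjugate, we have $L=A_Y=A_{Y'}$ for independent sets $Y\subseteq T$ and $Y'\subseteq S$. Note that $|Y|=|Y'|\geq2$. Let $E$ be the set of unmatched right-angled $t\in T$ with $t^\perp=Y$, and define $E'\subseteq S$ likewise. At least one of these sets is non-empty.

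Call the components of $\Gamma_T\setminus(Y\cup E)$ \emph{pieces}. For a piece $C$, let $\partial C\subseteq Y$ be the set of vertices of $Y$ adjacent to $C$, and put $H_C=A_{C\cup\partial C}$. By $2$-connectedness, $|\partial C|\geq2$. The presentation of $G$ exhibits it as a graph of groups with a central vertex group $L$. Each $H_C$ is amalgamated to $L$ along $A_{\partial C}$, and each element of $E$ is the stable letter of a loop and centralises $L$. Let $\cT$ be the Bass--Serre tree, and define $\cT'$ in the same way from $S$. In both trees, edge stabilisers are conjugate into the free group $L$.

\smallskip
\noindent\underline{Step 1}: \emph{Each $t\in T\setminus E$ fixes a vertex of $\cT'$. For each edge $f$ of $\Gamma_T$ disjoint from $E$, the group $A_f$ fixes a unique vertex $p_f$ of $\cT'$.}

Every clique of $\Gamma_S$ disjoint from $E'$ generates a subgroup fixing a vertex of $\cT'$. This applies to matched generators, to edges with label at least $3$, and to Euclidean triangles. By Lemma~\ref{lem:unmatched}, this proves the first assertion unless $t$ is unmatched and right-angled.

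In that case, Proposition~\ref{prop:unmatched}(ii) gives $t\in gA_{X_1}g^{-1}$ and $A_{t^\perp}=gA_{Y_1}g^{-1}$, with $X_1\subseteq S$ and $Y_1\subseteq X_1^\perp$. If $Y_1$ meets $E'$, then $X_1\subseteq Y'$, and $t$ fixes a vertex. If not, $A_{t^\perp}$ is generated by elements that commute with $t$ and fix vertices. If $t$ had an axis in $\cT'$, these elements would fix it pointwise, so $A_{t^\perp}$ would be conjugate into $L$. Lemma~\ref{lem:ribbon} would give $t^\perp\subseteq Y$, and minimality of the valence would give $t\in E$, a contradiction.

If $m_f=2$, then $A_f$ is generated by two commuting elements that fix vertices, so it fixes a vertex. If $m_f\geq3$, use Lemma~\ref{lem:edges}(i). The vertex is unique because $A_f$ is not free.

\smallskip
\noindent\underline{Step 2}: \emph{For each piece $C$ of $\Gamma_T$, the group $H_C$ fixes a vertex of $\cT'$.}

Since $C$ is connected, it suffices to show that $p_f=p_{f'}$ for any two edges $f=\{c,u\}$ and $f'=\{c,u'\}$ with $c\in C$. Suppose not, and let $\varepsilon$ be an edge of the segment $[p_f,p_{f'}]$. Then $c$ fixes $\varepsilon$. If another $c_1\in T$ fixed $\varepsilon$, then $\langle c,c_1\rangle$ would be conjugate into $L$. It would be free, so $\{c,c_1\}$ would be independent, and Lemma~\ref{lem:ribbon} would give $c\in Y$, which is false.

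Hence each element of $T\setminus(E\cup\{c\})$ has its non-empty fixed set on one side of $\varepsilon$, and $u,u'$ are on opposite sides. Adjacent generators outside $E\cup\{c\}$ are on the same side, by Step 1. All elements of $Y$ are on the same side, since $L$ fixes a vertex. As the neighbours of $E$ lie in $Y$, no path in $\Gamma_T\setminus\{c\}$ joins $u$ to $u'$. This contradicts $2$-connectedness.

\smallskip
\noindent\underline{Step 3}: \emph{There is a bijection $C\mapsto C'$ between the pieces of $\Gamma_T$ and those of $\Gamma_S$ such that $H_C$ is conjugate to $H_{C'}$. Moreover, $|E|=|E'|$.}

As $H_C$ is not free, Step 2 shows that it lies in a conjugate of some $H_{C'}$. By symmetry, the latter lies in a vertex stabiliser of $\cT$. But $H_C$ is itself a vertex stabiliser of $\cT$, and it fixes no other vertex. So both inclusions are equalities. Groups of distinct pieces of one graph are not conjugate, as they fix vertices in different orbits. This gives the bijection. The quotient of $G$ by the normal closure of $L$ and all the $H_C$ is free on $E$, and also free on $E'$.

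\smallskip
\noindent\underline{Step 4}: \emph{Construction of $\alpha$.}

Fix a piece $C$, and choose $g$ with $gH_Cg^{-1}=H_{C'}$. The group $gA_{\partial C}g^{-1}$ fixes the two distinct vertices of $\cT'$ with stabilisers $H_{C'}$ and $gLg^{-1}$, so it fixes an edge at the first one. Multiplying $g$ on the left by an element of $H_{C'}$, we get $gA_{\partial C}g^{-1}\subseteq A_{\partial C'}$. Symmetrically, $A_{\partial C'}$ is conjugate into $A_{\partial C}$. By Lemma~\ref{lem:ribbon}, $A_{\partial C}$ does not properly contain a conjugate of itself. Hence $g^{-1}A_{\partial C'}g=A_{\partial C}\subseteq A_{Y'}$.

Applying Lemma~\ref{lem:ribbon} to $S$, we write $g^{-1}=l_Ch$, with $l_C\in L$ and $h$ centralising $A_{\partial C'}$. Then $A_{\partial C}=l_CA_{\partial C'}l_C^{-1}$. The element $k_C=l_Cg=l_Ch^{-1}l_C^{-1}$ centralises $A_{\partial C}$, and conjugates $H_C$ to $l_CH_{C'}l_C^{-1}$.

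Let $\alpha$ be the identity on $L$, conjugation by $k_C$ on each $H_C$, and a bijection $E\to E'$ on the stable letters. Replacing each pair $(H_{C'},A_{\partial C'})$ by its conjugate under $l_C\in L$ gives another graph of groups decomposition of $G$. The map $\alpha$ is an isomorphism from the decomposition defined by $T$ onto this one, so it is an automorphism of $G$. It preserves the conjugacy class of each element of $T\setminus E$, and sends the non-empty set $E$ into $S$.
\end{proof}

The remaining unmatched generators are dealt with in the Coxeter group.

\begin{prop}\label{prop:blocks}
If $\Gamma_S$ and $\Gamma_T$ are both single edges or both $2$-connected, there is an admissible isomorphism $W_T\to W_S$.
\end{prop}

\begin{proof}
Two single edges with isomorphic groups have the same label. If it is odd, either bijection $T\to S$ is admissible. If it is even, distinct matched generators are matched with distinct elements of $S$, so one of the two bijections is admissible.

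Assume now that the graphs are $2$-connected. If $\alpha$ is as in Lemma~\ref{lem:exchange}, an admissible isomorphism for $\alpha(T)$ gives one for $T$. Applying that lemma finitely many times, we may assume that all right-angled generators are matched. By Proposition~\ref{prop:unmatched}(i), every unmatched $t\in T$ then has valence $2$ and lies in a Euclidean triangle $\Delta_t$. If no generator is unmatched, the argument of Case 2 below applies with $T_0=T$.

We will recognise the vertices of a Euclidean triangle group through the quotients by their normal closures. For the labels $(2,4,4)$, the quotient is abelian exactly for the vertex between the two edges labelled $4$. For the labels $(2,3,6)$, it is abelian exactly for the two ends of the edge labelled $3$.

\smallskip
\noindent\underline{Case 1}: $\Gamma_T$ is a Euclidean triangle. By Lemma~\ref{lem:same-euclid}, so is $\Gamma_S$, and the abelianisation shows that the labels agree. By the previous paragraph, there is a label-preserving bijection $T\to S$ that sends each matched generator into the odd component with which it is matched. It induces an admissible isomorphism.

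\smallskip
\noindent\underline{Case 2}: $\Gamma_T$ is not a Euclidean triangle. Let $T_0$ be the set of matched elements of $T$. For $t\notin T_0$, write $\Delta_t=\{t,a,c\}$ and $f=\{a,c\}$. By $2$-connectedness, $a$ and $c$ have valence at least $3$, so they are matched. As $t$ is conjugate to neither of them, both edges at $t$ have even label. So either $\Delta_t$ has labels $(2,4,4)$, or it has labels $(2,3,6)$ and $m_f=3$.

By Lemma~\ref{lem:same-euclid}, $A_{\Delta_t}$ is a Euclidean $S$-parabolic. By Lemmas~\ref{lem:edges}(ii) and~\ref{lem:euclid}(i), it has an Artin basis
$$S_t=\{b_t,a^{\pm1},c^{\pm1}\}$$
that is conjugate to a triangle of $\Gamma_S$. The triangles $\Delta_t$ and $S_t$ have the same labels, and the same label on $f$. We can arrange that the bijection $t\mapsto b_t$, $a\mapsto a^{\pm1}$, $c\mapsto c^{\pm1}$ preserves labels. For $m_f=2$, this is automatic. For $m_f=4$, it follows from the recognition of vertices above. For $m_f=3$, we conjugate $S_t$ if necessary by $aca$, which exchanges $a$ and $c$.

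The group $G$ is obtained from $A_{T_0}$ by amalgamating each $A_{\Delta_t}$ along its subgroup $A_f$. So it has a presentation with generating set $T'=T_0\cup\{b_t: t\notin T_0\}$, whose relations are those of $T_0$ and of the $S_t$. Adding the squares of these generators gives the Coxeter presentation of $W_T$, with $b_t$ in place of $t$.

Each element of $T'$ is conjugate to an element of $S^{\pm1}$. Since $T'$ generates the abelianisation, every odd component of $\Gamma_S$ occurs in this way. Hence the squares of $T'$ and of $S$ have the same normal closure, and we obtain an isomorphism $\theta\colon W_T\to W_S$. It is angle-compatible on the edges of $T_0$ by Lemma~\ref{lem:edges}(ii), and on the other edges by the choice of the $S_t$. It sends each $t\in T_0$ to the image of $t$ in $W_S$, so it is admissible.
\end{proof}

\paragraph{The case of connected graphs.}
A \textbf{block} of a connected graph is a maximal $2$-connected subgraph, or an edge lying on no cycle. An embedded path between two vertices of a block $B$ stays in $B$. So if an odd component $\kappa$ meets $B$, then $B\cap\kappa$ is an odd component of $B$.

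\begin{lem}\label{lem:gluing}
For each block $B$ of $\Gamma_S$ and each odd component $\kappa$ meeting $B$, choose $r_{B,\kappa}\in W_B$ conjugate in $W_B$ to a vertex of $B\cap\kappa$. Let $Q$ be the quotient of the free product of the $W_B$ by all relations $r_{B,\kappa}=r_{B_1,\kappa}$. Then there is an isomorphism $Q\to W_S$ that restricts to a conjugation on each $W_B$.
\end{lem}

\begin{proof}
We use induction on the number of blocks, the case of one block being trivial. Write $\Gamma_S=\Gamma_0\cup B$, where $B$ is a block meeting the union $\Gamma_0$ of the other blocks in a single vertex $c$. The odd component $\kappa$ of $c$ is the only one to meet both $\Gamma_0$ and $B$. By induction, $Q$ is an amalgam of $W_{\Gamma_0}$ and $W_B$, in which a $W_{\Gamma_0}$-conjugate of $c$ is identified with a $W_B$-conjugate of $c$. Conjugating each factor gives an isomorphism with $W_{\Gamma_0}*_{\langle c\rangle}W_B=W_S$.
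\end{proof}

Step 1 of the next proof is a case of the main result of \cite{JMS1}; we include the short argument available in dimension two.

\begin{prop}\label{prop:connected}
There is an angle-compatible isomorphism $W_T\to W_S$.
\end{prop}

\begin{proof}
A connected graph has at least three vertices if and only if its Artin group has an element with centraliser $\Z\times F$, for $F$ free and non-abelian. So by Proposition~\ref{prop:blocks}, we may assume that both graphs have at least three vertices.

Call a block \emph{toral} if it is an edge labelled $2$ with an end of valence $1$, which we call its \emph{leaf}. Let $\cT_S$ be the Bass--Serre tree of the decomposition of $G$ along the cut vertices of $\Gamma_S$. Its vertex groups are the groups of the blocks and of the cut vertices, and its edge groups are those of the cut vertices. Stabilisers of lines in $\cT_S$ are solvable, so every large element fixes a vertex.

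\smallskip
\noindent\underline{Step 1}: \emph{There is a bijection $B\mapsto B'$ between the non-toral blocks of $\Gamma_T$ and those of $\Gamma_S$, and there are elements $g_B$ with $g_BA_Bg_B^{-1}=A_{B'}$.}

Let $f$ be an edge of a non-toral block $B$ of $\Gamma_T$. If $m_f=2$, both ends of $f$ are large, so $A_f$ fixes a vertex of $\cT_S$. If $m_f\geq3$, then $z_f$ fixes a vertex. It fixes no edge, since $C(z_f)$ is not the product of $\Z$ with a free group. So $A_f=C(z_f)$ again fixes a vertex. In both cases this vertex $p_f$ is unique.

Suppose that $p_f\neq p_{f'}$ for two edges $f,f'$ of $B$ at a vertex $t$. Then $t$ fixes an edge $\varepsilon$ between them. No other element of $T$ fixes $\varepsilon$, whose stabiliser is cyclic. As in Step 2 of Lemma~\ref{lem:exchange}, the two sides of $\varepsilon$ disconnect $B\setminus\{t\}$, which is impossible. Thus $A_B$ lies in a conjugate of some $A_{B'}$.

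If $B'$ were toral, with cut vertex $c$, then $B$ would be an edge labelled $2$, and $A_B$ would be generated by large elements. But an element of $A_{B'}\setminus\langle c\rangle$ fixes only one vertex of $\cT_S$, so it has abelian centraliser. Then $A_B$ would be cyclic, which is false. So $B'$ is non-toral, and we conclude by symmetry, as in Step 3 of Lemma~\ref{lem:exchange}.

\smallskip
If all blocks are toral, both graphs are stars with all labels $2$. The abelianisation then shows that they are isomorphic. So we assume that this is not the case. Then every cut vertex lies in a non-toral block. Call an odd component \emph{shared} if it contains a cut vertex, or equivalently if it meets more than one block.

\smallskip
\noindent\underline{Step 2}: \emph{Let $B$ be a non-toral block of $\Gamma_T$, and let $t\in B$ lie in a shared odd component. Then $g_Btg_B^{-1}$ is conjugate in $A_{B'}$ to $s^{\pm1}$, for a cut vertex $s$ of $\Gamma_S$ lying in $B'$.}

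Up to conjugation in $A_B$, we may assume that $t$ is a cut vertex. Let $f$ be an edge at $t$ outside $B$. The centre of $A_f$ is not contained in $A_f\cap A_B=\langle t\rangle$, so $C(t)\not\subseteq A_B$. Thus $C(t)$ moves the vertex of $\cT_S$ with stabiliser $A_B$, and $t$ fixes an edge at that vertex. The claim follows, because $t$ is not a proper power.

\smallskip
By Step 2 and its symmetric version, conjugacy up to inversion defines a bijection $\kappa\mapsto\kappa'$ between the shared odd components of the two graphs. A non-toral block $B$ meets $\kappa$ if and only if $B'$ meets $\kappa'$.

\smallskip
\noindent\underline{Step 3}: \emph{The same number of toral blocks meet $\kappa$ and $\kappa'$.}

Let $M$ be the quotient of the abelianisation of $G$ by the images of the groups of the non-toral blocks. By Step 1, $M$ does not depend on the basis. It is free abelian on the leaves of the toral blocks of $\Gamma_T$. Let $t\in\kappa$, and let $\{c,u\}$ be a toral block with leaf $u$. If $c\in\kappa$, then $C(t)$ contains a conjugate of $u$. If $c\notin\kappa$, view $G$ as an HNN extension of $A_{T\setminus\{u\}}$ over $\langle c\rangle$ with stable letter $u$. Then $t$ fixes a vertex but no edge of the Bass--Serre tree. So $C(t)\subseteq A_{T\setminus\{u\}}$, and the $u$-coordinate vanishes on $C(t)$. The number of toral blocks meeting $\kappa$ is therefore the rank of the image of $C(t)$ in $M$. The same rank computes the number for $\kappa'$.

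\smallskip
We can now extend $B\mapsto B'$ to all blocks, so that $B$ meets a shared component $\kappa$ if and only if $B'$ meets $\kappa'$. For $B$ toral, let $\theta_B\colon W_B\to W_{B'}$ send the cut vertex to the cut vertex and the leaf to the leaf. For $B$ non-toral, the first sentence of this proof shows that $B$ and $B'$ are both edges or both $2$-connected. We let $\theta_B$ be the admissible isomorphism given by Proposition~\ref{prop:blocks} for the bases $g_BBg_B^{-1}$ and $B'$ of $A_{B'}$.

For each shared $\kappa$ and each block $B$ meeting it, choose a vertex $r_{B,\kappa}\in B\cap\kappa$. By Step 2 and admissibility, $\theta_B(r_{B,\kappa})$ is conjugate in $W_{B'}$ to a vertex of $B'\cap\kappa'$. Apply Lemma~\ref{lem:gluing} to $\Gamma_T$ with the elements $r_{B,\kappa}$, and to $\Gamma_S$ with the elements $\theta_B(r_{B,\kappa})$. Odd components that are not shared contribute no relation. We obtain an isomorphism $W_T\to W_S$ that agrees with $\theta_B$ on each $W_B$, up to conjugation. Every edge lies in a block, so this isomorphism is angle-compatible.
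\end{proof}

\paragraph{The general case.}
It remains to deal with disconnected graphs, and to return to the graphs themselves.

\begin{proof}[Proof of Theorem D]
The group $A_\Gamma$ has cohomological dimension at most $2$, so it does not contain $\Z^3$. The Artin group of a triangle with $1/p+1/q+1/r>1$ contains $\Z^3$ (see for instance \cite[Section 1]{Sar}). Hence $\Lambda$ is two-dimensional.

The Artin group of a connected graph with an edge is non-cyclic and freely indecomposable. Indeed, in any free splitting, each edge group fixes a vertex, since it is non-cyclic with non-trivial centre. A generator fixes at most one vertex, so these vertices coincide. By the uniqueness of the Grushko decomposition, there is a bijection between the components of $\Lambda$ and those of $\Gamma$ under which the Artin groups are isomorphic. Isolated vertices correspond to isolated vertices, and Proposition~\ref{prop:connected} applies to the other components. The free product of the resulting isomorphisms is an angle-compatible isomorphism $W_\Lambda\to W_\Gamma$.
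\end{proof}

\begin{proof}[Proof of Theorem A]
Twist-equivalent graphs define isomorphic Artin groups. Conversely, suppose that $A_\Lambda\cong A_\Gamma$. By Theorem~D, $W_\Gamma$ has a Coxeter generating set with graph $\Lambda$ that satisfies the hypothesis of Theorem~\ref{thm:Fio} with respect to the standard one. So these generating sets differ by elementary twists and a conjugation. By the discussion after Theorem~\ref{thm:Fio}, $\Gamma$ and $\Lambda$ are twist-equivalent.
\end{proof}

Corollaries~B and~C follow at once: a twist preserves the number of vertices and the multiset of labels, and a graph with only even labels admits no twist.

\end{document}
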